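\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theor}{Theorem}
\renewcommand{\thetheor}{\Alph{theor}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Zh}{\widehat{\mathbb Z}}
\newcommand{\HH}{\mathbb H}
\newcommand{\B}{\mathfrak B}
\newcommand{\F}{\mathcal F}

\begin{document}

\title{Essential tori and the rank problem for 3--manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an algorithm that computes the minimal number of generators of the fundamental group of a compact orientable 3--manifold, provided that its torus decomposition has no self-glued Seifert piece and no twisted $I$--bundle over the Klein bottle. This covers all knots and links in $S^3$, all homology spheres, and a cover of degree at most two of every compact orientable 3--manifold. The same method computes the meridional rank of every link.
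\end{abstract}

\maketitle

\section{Introduction}

We write $\rk(G)$ for the \emph{rank} of a finitely generated group $G$, the least number of elements that generate it. To solve the \emph{rank problem} in a class of groups is to give an algorithm which computes $\rk(G)$ from any finite presentation of any member $G$ of the class.

For 3--manifold groups the word, conjugacy and membership problems are known to be decidable \cite{AFW,FW}. The rank is harder to reach. It cannot be replaced by the Heegaard genus, since the two differ for some Seifert manifolds \cite{BZ}, graph manifolds \cite{SW} and hyperbolic manifolds \cite{Li}. Negative curvature alone does not suffice either, since the rank of a word-hyperbolic group is not computable \cite{BMS}.

Kapovich and Weidmann \cite{KW05} solved the rank problem for torsion-free word-hyperbolic Kleinian groups, and listed 3--manifold groups among the classes in which it is open. Much less is known in the presence of $\Z^2$. Boileau and Zieschang \cite{BZ} found the ranks of closed orientable Seifert manifolds with orientable base. Boileau and Weidmann \cite{BW} described the two-generator manifolds with a nontrivial torus decomposition. Weidmann and Weller \cite{WW} proved finiteness theorems for subgroups of bounded rank in Kleinian groups with cusps. Here we compute the rank for manifolds assembled from any number of hyperbolic and Seifert pieces.

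\begin{defn}\label{class}
Split a compact orientable 3--manifold $M$ along spheres and discs into irreducible manifolds with incompressible boundary. Cut those which are neither Seifert nor Sol manifolds along their canonical (JSJ) tori into Seifert and hyperbolic pieces. We call $M$ \emph{admissible} if no such piece is the twisted $I$--bundle over the Klein bottle, and no torus has the same Seifert piece on both sides. Let $\mathcal N$ be the class of fundamental groups of admissible manifolds.
\end{defn}

\begin{theor}\label{A}
The rank problem is decidable in the class $\mathcal N$.
\end{theor}

Every closed surface in a $\Z/2$--homology sphere is orientable and separating. Hence $\mathcal N$ contains the groups of these manifolds and of all knots, links and graphs in them. It contains the finitely generated torsion-free discrete subgroups of $\mathrm{PSL}_2(\mathbb C)$. Every compact orientable 3--manifold has an admissible cover of degree at most two (Remark~\ref{cover}). We do not settle the problem for non-admissible or non-orientable manifolds. Remark~\ref{limit} describes the arithmetic question that a self-glued Seifert piece raises.

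The \emph{meridional rank} of a link is the least number of meridians that generate its group; see \cite{BDJW} for its relation to the bridge number.

\begin{theor}\label{Bthm}
There is an algorithm that computes the meridional rank of any link in $S^3$.
\end{theor}

The method of \cite{KW05} builds a generating tuple through subgroups taken from computable finite lists. Such lists fail to exist already in $\Z^2$. For instance, each of the groups $\langle (0,2),(2^j,1)\rangle$ is maximal among those generated by $(0,2)$ and one further element. Moreover, a Seifert piece carries powers of its fiber from one torus to another. Whether a tuple generates may therefore depend on divisibility relations between unbounded integers in distant parts of the manifold.

For this reason we fold whole families of graphs of groups at once. The combinatorial data of a family are explicit, while its arithmetic data range over the solutions of a system of $p$--adic conditions, one for each prime. Work of Ax \cite{Ax} lets us decide whether such a system is solvable. The main point is to keep general Diophantine equations from appearing. We show that a boundary slope which varies within a family always generates a free factor (Lemma~\ref{freefactor}). It can then be exchanged for any other element of its torus, and the resulting condition can be tested one prime at a time.

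Our folds descend from those of Stallings \cite{St}, Bestvina--Feighn \cite{BF} and Kapovich--Weidmann--Myasnikov \cite{KWM}. Carrier graphs with peripheral vertices, taken up to bending, appear in \cite{WW}. The geometric part of our argument is a version of the Nielsen method of \cite{KW04,W02} and of the combination theorems of \cite{MP,WW}. As in \cite{KW05}, we use tameness to identify the geometrically infinite subgroups, and we obtain no bound on the running time.

\section{Reduction to standard groups}

\begin{defn}
A \emph{standard group} is a torsion-free, non-cyclic, freely indecomposable group $G$ acting on a tree $T$, without inversions and with finite quotient, as follows. We allow edges with a single endpoint; these represent boundary tori.
\begin{enumerate}
\item[(S1)] Each edge stabilizer $P_e$ is isomorphic to $\Z^2$.
\item[(S2)] Each vertex stabilizer $G_v$ has a normal subgroup $Z_v$ such that $Q_v=G_v/Z_v$ is a non-elementary geometrically finite group. The edges at $v$ are in equivariant bijection with the parabolic fixed points of $Q_v$. Either $v$ is \emph{Kleinian}, meaning that $Z_v=1$ and $Q_v\le\mathrm{PSL}_2(\mathbb C)$, or $v$ is \emph{Seifert}, meaning that $Z_v\cong\Z$, that $Q_v$ acts on $\HH^2$ without reflections, and that $Q_v$ acts on $Z_v$ by its orientation character.
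\item[(S3)] If $v,w$ are adjacent Seifert vertices, then $Z_v\cap Z_w=1$, and $v,w$ lie in different orbits.
\end{enumerate}
A standard group is given by its graph of groups, together with algebraic matrices and a finite-sided fundamental polyhedron for each $Q_v$.
\end{defn}

For an edge $e$ at $v$, the group $Z_v$ is a direct summand of $P_e$. An element fixing two edges at $v$ lies in $Z_v$. By (S3), the fixed set of a nontrivial element of $G$ therefore has diameter at most $2$.

\begin{prop}\label{reduce}
From a presentation of a group in $\mathcal N$ one can compute a decomposition as a free product of standard groups and groups of known rank.
\end{prop}

\begin{proof}
Enumerate triangulated compact orientable 3--manifolds and Tietze transformations. Decompositions along spheres, discs and tori are computable \cite{JT,AFW}, so we eventually find an admissible manifold with the given group. It remains to treat an irreducible admissible $M$ with incompressible boundary.

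Suppose that $M$ is neither a Sol manifold nor a Seifert manifold with non-hyperbolic base. By geometrization, its torus decomposition makes $\pi_1M$ a standard group. For pieces with boundary of higher genus we use a geometrically finite structure whose only cusps are the tori \cite{Ka}. The structures can be chosen with algebraic matrices, since they form open subsets of varieties defined over $\Q$. They are found by enumeration and certified by Poincar\'e's polyhedron theorem \cite{EP}.

The remaining manifolds are found by enumerating their models. Each has a two-generated group, or is a torus bundle, or is a union of two twisted $I$--bundles over the Klein bottle. In the first case we test whether the group is abelian and compute its abelianization. In the other two cases the rank is $2$ or $3$.

A generating pair of $\Z^2\rtimes_A\Z$ is Nielsen equivalent to a pair with one entry $u\in\Z^2$ and the other generating the quotient $\Z$. So the rank is $2$ exactly when the binary quadratic form $\det(u,Au)$ represents $\pm1$, which is decidable.

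Finally let $G=K_1*_PK_2$ with $K_1,K_2$ Klein bottle groups. As $G/P$ is infinite dihedral, a generating pair is Nielsen equivalent to a pair with $g_i\in K_i-P$. Such a pair generates if and only if $P$ is the normal closure of $g_1^2,g_2^2$. The possible values of $g_i^2$ are the odd powers of one element $c_i$. It suffices to test $c_1,c_2$.
\end{proof}

\begin{rem}\label{cover}
In the torus decomposition of Definition~\ref{class}, replace the boundary of each twisted $I$--bundle by its core Klein bottle. Intersection number mod $2$ with the resulting surface defines a cover of degree at most two. The torus decompositions in this cover have bipartite graphs and no twisted $I$--bundles over the Klein bottle. So the cover is admissible.
\end{rem}

\begin{conv}
From now on $G$ is a standard group. We fix representatives for the orbits of vertices and edges of $T$. For each representative $v$ we fix a point $o$ with trivial stabilizer in the convex hull of the limit set of $Q_v$. We also fix an equivariant family of horoballs $Y_e$, indexed by the edges at $v$, that miss $o$ and are at least $100$ apart. The part of the convex hull outside these horoballs lies within a computable distance of $Q_vo$.
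\end{conv}

\section{Subgroups of the vertex groups}

The next definition lets us treat Seifert fibers and virtual fibers in the same way.

\begin{defn}[Frames]
A \emph{frame} at $v$ is a pair $N\le D$ of subgroups of $G_v$ of one of three kinds:
\begin{itemize}
\item \emph{rigid}: $v$ is Kleinian and $N=D=1$;
\item \emph{Seifert}: $v$ is Seifert, $N=1$ and $D=Z_v$;
\item \emph{fibered}: $v$ is Kleinian, $D$ is normal of finite index, and $N$ is the finitely generated kernel of an epimorphism $D\to\Z$.
\end{itemize}
Choose $\alpha$ generating $D$ modulo $N$. Given $c_1,\dots,c_q\in G_v$ normalizing $N$, and a \emph{code} $t\in\Z^q$, put
\[
U(t)=\langle N,\ c_1\alpha^{t_1},\dots,c_q\alpha^{t_q}\rangle .
\]
The \emph{base} $\overline U=U(t)D$ does not depend on $t$. The \emph{modulus} $n(t)\ge0$ is defined by $U(t)\cap D=N\langle\alpha^{n(t)}\rangle$. In a rigid frame we put $n(t)=0$ and require $U(t)$ to be geometrically finite. We call $U(t)$ \emph{exact} if $n(t)=0$, and \emph{modular} otherwise.
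\end{defn}

\begin{lem}\label{affine}
In a Seifert or fibered frame one can compute integral affine forms $\lambda_1,\dots,\lambda_j$ with $n(t)=\gcd_i\lambda_i(t)$. For $g\in\overline U$ one can compute an affine form $\lambda_g$ such that
\[
g\alpha^s\in U(t)\iff s\equiv\lambda_g(t)\pmod{n(t)}.
\]
For an edge $e$ at $v$, the map $g\mapsto\lambda_g(t)$ is a homomorphism $P_e\cap\overline U\to\Z/n(t)$ with kernel $P_e\cap U(t)$.
\end{lem}

\begin{proof}
The group $\overline U/D$ is finite or is a finitely generated discrete group of isometries of $\HH^2$. So we can compute a presentation on the images of the $c_i$, in the latter case from a fundamental polygon. Modulo $N$, a word $w$ evaluated at the $c_i\alpha^{t_i}$ equals $w(c_1,\dots,c_q)$ times a power of $\alpha$ whose exponent is linear in $t$. The relators give the $\lambda_i$, and a word representing $gD$ gives $\lambda_g$.

The abelian group $P_e$ meets $D$ outside $N$. In the fibered case this holds because $N$ is a surface group containing no $\Z^2$. Hence $P_e\cap\overline U$ centralizes $D/N$, which gives the last claim.
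\end{proof}

\begin{rem}\label{fibered}
We record three facts about a fibered frame.

(1) The group $P_e\cap N$ is nontrivial. If $U(t)$ is exact, then by Lemma~\ref{affine} the group $P_e\cap U(t)$ consists of the elements of $P_e\cap\overline U$ that have a positive power in $N$. In particular it does not depend on $t$.

(2) There is a computable $d\ge1$ with $\alpha^d\in N(P_e\cap D)$ for all $e$. The orbits of $U(t)$ on the edges at $v$ are those of $U(t)\langle\alpha^d\rangle$, so they depend only on $t$ mod $d$.

(3) If $D'\le D$ is normal of finite index in $G_v$, then $(N\cap D',D')$ is a fibered frame, with a generator $\alpha'\in N\alpha^d$ for some $d\ge1$. On a residue class $t=t^0+dt'$, the group $U(t)$ is generated by $N\cap D'$, finitely many fixed elements of $N$, and the elements $c_i\alpha^{t^0_i}(\alpha')^{t'_i}$. We call this \emph{refining} the frame.
\end{rem}

For $B\le Q_v$ let $B_e$ denote the stabilizer of the edge $e$.

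\begin{prop}\label{gf}
Given finitely many generators of $B\le Q_v$, an algorithm either finds a fibered frame in which $B$ is exact, or certifies that $B$ is geometrically finite.

In the second case it solves the membership problem for $B$, decides whether two edges are in the same $B$--orbit, and lists the orbits of edges with $B_e\ne1$. Suppose further that we are given finitely many edges, the union $\mathcal E$ of whose orbits contains all edges with $B_e\ne1$. Put $W=Bo\cup\bigcup_{e\in\mathcal E}Y_e$. Then the algorithm computes $\kappa$ such that:
\begin{enumerate}
\item[(a)] the convex hull of $W$ lies within $\kappa$ of $W$;
\item[(b)] for each given edge $e$, the nearest point projection of $W-Y_e$ to $Y_e$ lies within $\kappa$ of $B_eo$.
\end{enumerate}
\end{prop}

\begin{proof}
By tameness \cite{Ag,CG} and the covering theorem \cite{Ca}, either $B$ is geometrically finite, or $v$ is Kleinian and $B$ is commensurable with the fiber $N_1$ of a finite index subgroup $N_1\rtimes\Z$ of $G_v$.

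In the latter case take a characteristic subgroup $N_2$ of finite index in $N_1$ with $N_2\le B$. Let $D$ be the normal core of $N_2\rtimes\Z$, and let $N=N_2\cap D$. Commensurable kernels of epimorphisms $D\to\Z$ are equal, so $B$ normalizes $N$. Such a frame is found by enumeration. In parallel we search for a finite-sided Dirichlet polyhedron for $B$, certified by Poincar\'e's theorem. This search halts exactly when $B$ is geometrically finite \cite{Bo,EP}.

The polyhedron solves the membership problem and exhibits the cusps. A parabolic point of $Q_v$ is not conical, so it is either parabolic for $B$ or outside the limit set of $B$. It therefore has a translate in the closed polyhedron, and the face pairings decide the orbit question.

Let $\Omega$ consist of $Bo$ and the centers of the $Y_e$ with $e\in\mathcal E$. Consider the geodesics with endpoints in $\Omega$. By geometric finiteness, their parts outside the interiors of these horoballs stay within a bounded distance of $Bo$, and the polyhedron gives such a bound. This yields (a). It also shows that each point of the projection in (b) is close to $bo$ for some $b\in B$. Then $b^{-1}Y_e$ is one of the finitely many horoballs close to $o$. So $b$ lies in one of finitely many computable right cosets of $B_e$, which yields (b).
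\end{proof}

\section{Systems of local conditions}

Write $\Zh=\prod_p\Z_p$. We call $x\in\Zh$ \emph{regular} if $x=nu$ with $n$ a positive integer and $u\in\Zh^\times$. We call it \emph{$d$--rational} if moreover $u\equiv1\pmod d$.

\begin{defn}
A \emph{system} is a first-order formula $\varphi(x_1,\dots,x_m)$ in the language of rings, together with declarations that certain variables $x_i$ are regular or $d_i$--rational. A \emph{solution} is a point of $\Zh^m$ which satisfies the declarations and whose $p$--component satisfies $\varphi$ in $\Z_p$ for every prime $p$.
\end{defn}

We use the following results of Ax--Kochen \cite{AK}, Cohen \cite{Co} and Ax \cite{Ax}. The theory of $\Z_p$ is decidable, uniformly in $p$. Further, from a sentence one can compute a finite Galois extension of $\Q$, a union of conjugacy classes in its Galois group, and a bound, such that for $p$ beyond the bound the sentence holds in $\Z_p$ exactly when the Frobenius class of $p$ lies in that union.

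By Chebotarev's theorem one can then decide whether a sentence holds for infinitely many primes in a given residue class, and list these primes if it does not. The same results underlie the decidability of the ring of adeles; see \cite{De}.

\begin{prop}\label{decide}
It is decidable whether a system has a solution.
\end{prop}

\begin{proof}
A finite idele can be written uniquely as $nu$ with $n\in\Q_{>0}$ and $u\in\Zh^\times$. The homomorphism sending it to $u$ mod $d$ is a product of local homomorphisms $\theta_p\colon\Q_p^\times\to(\Z/d)^\times$. For $p\nmid d$ we have $\theta_p(x)=p^{-v_p(x)}$.

Put $\Phi=\prod_i(\Z/d_i)^\times$. Let $\Theta_p\subseteq\Phi$ be the set of values of these homomorphisms on the solutions of $\varphi$ in $\Z_p$ whose declared variables are nonzero. The system is solvable if and only if:
\begin{enumerate}
\item for almost all $p$ there is a solution in $\Z_p$ whose declared variables are units;
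\item there are $\xi_p\in\Theta_p$, almost all trivial, with $\prod_p\xi_p=1$.
\end{enumerate}
Condition (1) is decidable by the results above. Suppose that it holds.

Each $\Theta_p$ is computable, because $\theta_p$ depends only on classes modulo $|\Phi|$--th powers. For $p$ in a fixed invertible class modulo $\prod d_i$, the statement $\xi\in\Theta_p$ involves only valuations modulo $|\Phi|$, so it is expressed by a single sentence. We can therefore compute the set of those $\xi$ that lie in infinitely many $\Theta_p$, and the subgroup $\Phi_0$ that they generate. We can also compute a finite set $S$ of primes outside which $1\in\Theta_p\subseteq\Phi_0$. Now (2) holds if and only if the product set $\prod_{p\in S}\Theta_p$ meets $\Phi_0$.
\end{proof}

\begin{conv}[Profinite codes]\label{codes}
A finite index subgroup of a given free abelian group $V$ is coded by a basis of its closure in $V\otimes\Zh$.

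In a Seifert or fibered frame, let $\hat t\in\Zh^q$ be such that the $\lambda_i(\hat t)$ generate an ideal $n\Zh$ with $n\ge1$. Then $\hat t$ codes the modular group $U(\hat t)=U(t)\langle\alpha^n\rangle$, where $t\in\Z^q$ and $t\equiv\hat t\pmod n$. This group has modulus $n$, and the notation agrees with the old one for integral codes. Lemma~\ref{affine} and Remark~\ref{fibered}(2),(3) remain valid for such codes.

A relation between codes is \emph{local} if it says that a computable formula holds at every prime. Congruence conditions are local. By Lemma~\ref{affine}, so are inclusions between coded groups and their intersections with $D$ or $P_e$. For subgroups $U\le U'$ of $\Z^2$, the condition that $U'/U$ is generated by $j$ elements is local too.
\end{conv}

An \emph{affine lattice} is a coset of a subgroup of $\Z^q$.

\begin{lem}\label{approx}
Let $t$ range over an affine lattice. One can compute finitely many systems whose solutions code exactly those groups $U(t)$ that are modular.
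\end{lem}

\begin{proof}
Use coordinates on the affine lattice, and let $\hat t$ range over its closure. We require that the $\lambda_i(\hat t)$ generate the same ideal as some regular element, say $n\Zh$. We must arrange that there is an integral $t\equiv\hat t\pmod n$ with $n(t)=n$, without excluding any integral point with nonzero modulus. Let $E$ be the group of affine forms spanned by the $\lambda_i$. If $E=0$ there is nothing to code.

If $E$ contains a nonzero constant $c$, take $t\equiv\hat t\pmod c$. Otherwise the Smith normal form gives coordinates in which $E$ has a basis $d_it_i+b_i$ with $d_i\ge1$.

Suppose that $E$ has rank one. For each sign we form a system by also declaring $\pm(d_1\hat t_1+b_1)$ to be $d_1$--rational. Then $t_1=(\pm n-b_1)/d_1$ is an integer congruent to $\hat t_1$ modulo $n$, as required.

Suppose that $E$ has rank at least two, and put $h=nd_2$. Choose $t\equiv\hat t\pmod{h^2}$ with $d_1t_1+b_1\ne0$. Then change $t_2$ within its class so that $d_2t_2+b_2$ is divisible by no prime $p\nmid h$ that divides $d_1t_1+b_1$. Now $n(t)$ and $n$ have the same valuation at every prime.
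\end{proof}

\section{A Nielsen lemma}

The following is a variant of \cite[Theorem~2.4]{KW04}. We need a separation statement in addition to freeness, so we give a proof. It uses carrier graphs of almost minimal length, in the spirit of \cite{Wh}.

\begin{lem}\label{nielsen}
Let $\Gamma=\Gamma_1*\dots*\Gamma_s*F$, with $s\ge1$ and $F$ free, act isometrically on a tree, on $\HH^2$ or on $\HH^3$. Put $m=s-1+\rk(F)$. Let $C_i$ be nonempty closed convex $\Gamma_i$--invariant sets. Suppose that every nontrivial element of $\Gamma_i$ moves every point at distance at least $\theta$ from $C_i$ by more than $10$. From $m$, $\theta$ and $K\ge0$ one can compute $L$ such that one of the following holds.
\begin{enumerate}
\item[(0)] The sets $\gamma C_i$, indexed by the pairs $(i,\gamma\Gamma_i)$, are more than $K$ apart.
\item[(1)] The group $\Gamma$ splits over a graph with $m$ edges, trivial edge groups and vertex groups $\Gamma_1,\dots,\Gamma_s$. Some edge of the Bass--Serre tree joins two vertices whose sets $\gamma C_i$ are within $L$ of each other.
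\item[(2)] The group $\Gamma$ splits over a graph with $m+1$ edges, trivial edge groups and vertex groups $\Gamma_1,\dots,\Gamma_s,1$. The last vertex carries a loop representing an element that moves some point by at most $L$.
\end{enumerate}
\end{lem}

\begin{proof}
A \emph{web} is a splitting of $\Gamma$ with trivial edge groups, with one distinguished vertex for each $\Gamma_i$, and with all other vertices of trivial group and valence at least three. To the vertices of its tree we assign sets equivariantly: the $\gamma C_i$ to the distinguished vertices, and points to the others. A web has at most $3m$ edges. The length of an edge is the distance between the sets at its ends.

Take a web whose total length is within $1$ of the infimum. Let $1=L_0<\dots<L_{3m+1}$ grow fast enough for the argument below, and put $L=3mL_{3m}$. For some $i\le3m$ no edge has length in $(L_i,L_{i+1}]$. Call the edges of length at most $L_i$ short.

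Suppose that some component of the short subgraph contains a cycle or two distinguished vertices. Then there is a short path through undistinguished vertices that either has distinguished ends or is a cycle. Contracting a suitable forest, which contains all edges of this path but one, gives (1) or (2).

Otherwise contract each component of the short subgraph to one of its vertices, the distinguished one if there is one. Each edge grows by at most $6mL_i$. So the new web is within $\Delta=18m^2L_i+1$ of the infimum, and no edge has shrunk by more than $\Delta$. Put $\tau=\theta+\Delta+20$. We may assume that all edges are much longer than $\tau$ and $K$. Realize them by shortest segments.

Let $\sigma,\sigma'$ be the segments of two distinct edges of the tree leaving a vertex with set $C$. We claim that $d(\sigma(\tau),\sigma'(\tau))>10$. If the two oriented edges are in the same orbit, this is our hypothesis. If they are not and the claim fails, fold their initial parts together, placing the new vertex at $\sigma(\tau)$. Erase any undistinguished vertex of valence two. The result is a web that is shorter by at least $\tau-10>\Delta$, which is impossible.

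Both segments realize the distance to $C$. By thinness of quadrilaterals, any geodesic joining points of $\sigma$ and $\sigma'$ beyond time $\tau$ therefore passes close to $\sigma(\tau)$ and $\sigma'(\tau)$. So the path made of $\sigma^{-1}$, a segment in $C$ and $\sigma'$ is geodesic up to an additive error depending only on $\tau$. If $L_{i+1}$ is large in terms of $\tau$ and $K$, the local-to-global principle shows that reduced paths in the tree give uniform quasigeodesics, and (0) follows.
\end{proof}

\section{Diagrams and their families}

\begin{defn}[Diagrams]
A \emph{diagram} $\B$ is a finite connected graph whose nodes are \emph{blocks} and \emph{ports}.

A block $b$ has a location $[b]$, which is one of our representative vertices. It carries a group $U_b\le G_{[b]}$ of the form $U(t)$ in some frame, and we apply the words rigid, Seifert, fibered, exact and modular to $b$ itself. A port $a$ has a location $[a]$, which is a representative edge, and a group $U_a\le P_{[a]}$.

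Each oriented link $\ell$ has a label $g_\ell\in G$, and the reversed link has the inverse label. There are three kinds of links.
\begin{itemize}
\item A \emph{tie} runs from a block $b$ to a port $a$, and $g_\ell[a]$ is an edge at $[b]$, called the \emph{edge of the tie}. Its \emph{side} is the endpoint $g_\ell^{-1}[b]$ of $[a]$. Its \emph{peripheral group} is $\Pi_\ell=P_{[a]}\cap g_\ell^{-1}U_bg_\ell$.
\item A \emph{chord} joins blocks with the same location $v$, and $g_\ell\in G_v$.
\item A \emph{loop} joins a port $a$ to itself, and $g_\ell\in P_{[a]}$.
\end{itemize}
Every port has a tie. Ties at exact Seifert blocks are declared either \emph{free} or \emph{bound}, and all other ties are bound.
\end{defn}

We make $\B$ a graph of groups as follows. A free tie gets the trivial group, a bound tie gets $\Pi_\ell\cap U_a$, and a loop at $a$ gets $U_a$. A chord from $b$ to $b'$ gets $U_b\cap g_\ell U_{b'}g_\ell^{-1}\cap Z_v$. The attaching maps are given by inclusion and by conjugation by the label. Let $\Lambda(\B)$ be the fundamental group.

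The \emph{value} of a path $u_0\ell_1u_1\cdots\ell_nu_n$, with the $u_i$ in the node groups, is $u_0g_{\ell_1}u_1\cdots g_{\ell_n}u_n$. This defines a homomorphism $\Lambda(\B)\to G$, whose image we call the \emph{image of $\B$}. If the image is $G$, we say that $\B$ \emph{generates}.

We may multiply a label by elements of the adjacent node groups. We may also conjugate a node by an element stabilizing its location, adjusting the labels accordingly. These operations change neither $\Lambda(\B)$ nor the conjugacy class of the image.

\begin{defn}[Families]
A \emph{family} $\F$ is given by the following finite data:
\begin{enumerate}
\item the graph, the kinds of its links, the locations, and the edges of the ties;
\item for each block, a frame, the elements $c_i$, and whether the block is exact;
\item for each port $a$, a direct summand $V_a$ of $P_{[a]}$ in which $U_a$ has finite index;
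\item for each exact block, an affine lattice of codes of exact groups;
\item a system whose solutions provide codes for all ports and all modular blocks.
\end{enumerate}
The \emph{members} of $\F$ are the diagrams obtained by choosing, independently, a point in each affine lattice, a solution of the system, and any labels compatible with (1). We require each bound tie at an exact Seifert block to have a nontrivial peripheral group that is \emph{constant}, that is, independent of the code.
\end{defn}

At rigid and exact fibered blocks all peripheral groups are constant, by Remark~\ref{fibered}(1). We can \emph{split} a family into finitely many according to the residue classes of its codes. When a family is modified, the old variables of its system are kept as auxiliary variables.

A diagram is \emph{saturated} if the following hold for every tie $\ell$ from $b$ to $a$, where $(N,D)$ is the frame of $b$, and for every chord.
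\begin{enumerate}
\item[(T1)] If $\ell$ is bound, then $\Pi_\ell\le U_a$.
\item[(T2)] We have $g_\ell U_ag_\ell^{-1}\cap D\le U_b$. If $b$ is modular, then $g_\ell U_ag_\ell^{-1}\cap\overline U_b\le U_b$.
\item[(T3)] Blocks joined by a chord have the same intersection with $Z_v$.
\end{enumerate}
To \emph{saturate} a diagram, we repeatedly enlarge node groups as these conditions demand. When a block becomes modular, all its ties become bound. Each step preserves the bases and the image, and induces an epimorphism of fundamental groups.

\begin{lem}\label{saturate}
The saturations of the members of a family form a computable family.
\end{lem}

\begin{proof}
Call a step a \emph{jump} if it raises the rank of a port group or makes a block modular. For a bound tie, $\Pi_\ell$ is either constant or of finite index in $P_{[a]}\cap g_\ell^{-1}\overline U_bg_\ell$. Hence the data of the family determine which steps are jumps.

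A jump at a port relates old and new codes locally. A jump at a block replaces $U(t)$ by $U(t)\langle\alpha^n\rangle$, where $n\ne0$ comes from the system. The result depends only on $t$ mod $n$. So we may replace the affine lattice by its closure in $\Zh^q$ and add this to the system.

After finitely many jumps no more are possible. The saturation is then the least enlargement satisfying (T1)--(T3) with the same exact blocks, bases and $V_a$. Such enlargements are chosen independently at each prime, and (T1)--(T3) are local. So being the least one is a local relation.
\end{proof}

A \emph{spare} at a port is a loop, or a free tie whose peripheral group is not constant in the family. In a given member, the \emph{element} of the spare is the label of the loop, or a generator of the infinite cyclic group $\Pi_\ell$.

\begin{lem}\label{freefactor}
Let $\ell$ be a spare tie at a block $b$, and let $B$ be the image of $U_b$ in $Q_{[b]}$. Then $B=B_e*B_0$, where $e$ is the edge of $\ell$. The factor $B_0$ is the free product of a free group and of one cusp subgroup for each $B$--orbit of edges of bound ties at $b$.
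\end{lem}

\begin{proof}
Since $b$ is exact, $B\cong U_b$ is torsion-free, and $\Sigma=\HH^2/B$ is a surface of finite type. The bound ties at $b$ determine cusps of $\Sigma$. The tie $\ell$ determines a different cusp, as $\Pi_\ell$ is not constant. It suffices to show that $\Sigma$ has a further end.

The groups given by two codes differ by a cocycle $B\to Z_{[b]}$, twisted by the orientation character. This cocycle vanishes on the cusps of the bound ties. By Poincar\'e duality its values on the suitably oriented boundary curves of $\Sigma$ sum to zero. If there were no further end, it would vanish on $B_e$ as well, and $\Pi_\ell$ would be constant.
\end{proof}

Finally, delete the loops of a diagram and replace each port by one copy for each endpoint of its location, attaching each tie to the copy for its side. The components of the resulting graph are the \emph{clusters}. Each cluster lies over one representative vertex $v$. In a saturated diagram, (T1)--(T3) show that all node groups of a cluster, conjugated into $G_v$ by the labels, meet $Z_v$ in the same subgroup. We call it the \emph{fiber part} of the cluster.

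\section{The folding process}

Fix $k\ge0$ and nontrivial elements $\mu_1,\dots,\mu_r$ of stabilizers of representative edges, where $r\ge0$. Theorem~\ref{A} needs only the case $r=0$.

A diagram $\B$ is \emph{small} if $\Lambda(\B)$ is generated by $k$ elements together with elements $x_1,\dots,x_r$, where $x_i$ is conjugate in $\Lambda(\B)$ to a copy of $\mu_i$ in some port group. A family is \emph{sound} if all its members are small.

We now define five moves on saturated families. Where a move prescribes a condition, it is applied only to the members that satisfy it. When two ties are replaced by one, the new tie is bound if either old tie was. Ties at blocks that become modular become bound. Every move ends with saturation.

\medskip
\noindent\textbf{(M1) Merging ports.} Suppose that the edges of two ties $\ell\ne\ell'$ at $b$ are in the same $U_b$--orbit. Multiply $g_{\ell'}$ by an element of $U_b$ to make them equal. If the two ports differ, conjugate one so that the labels agree, and identify the ties and the ports. The new port group is the product of the old ones. If the ports coincide, replace $\ell'$ by a loop labelled $g_\ell^{-1}g_{\ell'}$.

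\medskip
\noindent\textbf{(M2) Joining.} Choose blocks $b,b'$ at $v$ and $h\in G_v$ in one of these ways.
\begin{enumerate}
\item[(a)] The element $h$ labels a chord from $b$ to $b'$, which is removed.
\item[(b)] Distinct ties $\ell,\ell'$ run from $b,b'$ to the same side of one port. Here $h=g_\ell g_{\ell'}^{-1}$, and $\ell'$ is identified with $\ell$.
\item[(c)] A tie $\ell$ runs from $b=b'$ to a port with trivial group and with a loop labelled $z$. Here $h=g_\ell zg_\ell^{-1}$, and the loop is removed.
\item[(d)] A tie $\ell$ runs from $b=b'$ to $a$, and $h\in g_\ell U_ag_\ell^{-1}$.
\end{enumerate}
If $b=b'$, replace $U_b$ by $U'=\langle U_b,h\rangle$. Otherwise conjugate $b'$ by $h$ and identify it with $b$, with group $U'=\langle U_b,hU_{b'}h^{-1}\rangle$. In (a)--(c) we prescribe the coset $Z_vh$, unless $b$ or $b'$ is fibered, in which case we prescribe nothing. In (d) we prescribe the coset $Dh$, which must lie outside $\overline U_b$.

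\medskip
\noindent\textbf{(M3) Fixing a slope.} There are two forms.
\begin{enumerate}
\item[(a)] Prescribe a nontrivial value for the peripheral group of a free tie, and declare the tie bound.
\item[(b)] Delete a loop at $a$, and replace $U_a$ by a prescribed cyclic subgroup of $P_{[a]}$ containing $V_a$.
\end{enumerate}

\medskip
\noindent\textbf{(M4) Spending spares.} Choose $j\in\{1,2\}$ spares at a port $a$, with at most one tie on each side. Delete the chosen loops. Replace $U_a$ by any group $U_a'\ge U_a$ of finite index in $P_{[a]}$ such that $U_a'/U_a$ is generated by $j$ elements. For each chosen tie $\ell$, at a block $b$, replace $U_b$ by any modular group $U_b'$ with the same base such that:
\begin{itemize}
\item $U_b'$ contains $g_{\ell'}\Pi_{\ell'}g_{\ell'}^{-1}$ for every old bound tie $\ell'$ at $b$;
\item the new peripheral group of $\ell$ lies in $U_a'$.
\end{itemize}
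By (S3), two chosen ties belong to different blocks.

\medskip
\noindent\textbf{(M5) Shortening a chord.} Choose a cluster with $m\ge1$ chords and no fibered block, and delete its chords. Tie at most two new ports to its blocks. Add a new block $w$, joined by two links to nodes $x$ and $y$ of the cluster. Either $x,y$ are already present and we add $m-1$ further chords, or $x=y$ is one more new node and we add $m$ further chords. The cluster must again be connected. Its Euler characteristic is unchanged.

New nodes receive the fiber part as their group. New ties have prescribed edges, and are free where this is allowed. Finally, those of the two links from $w$ to $x,y$ that are chords are removed by (M2a).

\begin{prop}\label{computable}
The diagrams produced by a move are, up to the operations on labels described in the previous section, the members of finitely many computable saturated families.
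\end{prop}

\begin{proof}
Saturation is handled by Lemma~\ref{saturate}. The condition in (M1) is decided by Proposition~\ref{gf}, or by Remark~\ref{fibered}(2) after splitting. Move (M3a) imposes an affine equation on a code. The conditions in (M4) are local. It remains to treat (M2), where we may assume that $b$ is fibered if $b'$ is.

If both blocks are rigid, then $U'$ is a known group, and we apply Proposition~\ref{gf}. In case (d), the existence of $h$ is a local condition.

Otherwise let $(N,D)$ be the frame of $b$. If both blocks are fibered, refine their frames to have the same $D$. After splitting we have $h\in N\alpha^sh_0$ with $h_0$ fixed. In cases (a)--(c), the exponent $s$ ranges over an affine lattice, independently of the codes. In case (d) with $b$ exact, (T2) gives $g_\ell V_ag_\ell^{-1}\cap D\le N$, so $s$ is constant. In case (d) with $b$ modular, only the class of $s$ modulo the modulus matters, and the possible classes are described locally.

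Suppose that $U'$ normalizes $N$ and that, if $b'$ is fibered, $h$ conjugates its frame to $(N,D)$. This depends only on the bases and on $h_0$, and it always holds at a Seifert vertex. Then $U'$ has a code in the frame $(N,D)$ which is an affine function of $s$ and the old codes.

If one of the blocks is modular, the integral parameters matter only modulo its modulus, so they may range over the closures of their affine lattices. If both blocks are exact, the parameters for which $U'$ is exact form an affine lattice or the empty set, and Lemma~\ref{approx} handles the others. At a new exact Seifert block, the peripheral group of a bound tie is cyclic, has a known image in $Q_v$, and contains a nontrivial constant group. So it is constant.

Suppose instead that the above assumption fails. Then $U'$ contains $N$ and a known kernel $N_1\ne N$ of another epimorphism $D\to\Z$. The group $NN_1$ has finite index in $G_v$. Refine so that $D\le NN_1$, and split again. Now $U'=U'D$ is a known subgroup of finite index, and the new block is rigid.

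In the fibered cases the edges of the ties inherited from $b'$ depend on $h$. By Remark~\ref{fibered}(2), their $U'$--orbits are fixed once we split according to a residue class of $s$. We multiply their labels by elements of $U'$ to fix the edges themselves.
\end{proof}

\begin{prop}\label{sound}
Moves take sound families to sound families.
\end{prop}

\begin{proof}
Let $\B'$ be produced by a move, before saturation. We find a member $\B$ of the old family and an epimorphism $\Lambda(\B)\to\Lambda(\B')$ which, up to conjugacy, is the inclusion on each port group.

For (M1), (M2) and (M3a) we take the natural map from the member that gave rise to $\B'$. For (M3b) we send the deleted loop to a generator of the new port group.

For (M5), consider the diagram before the final applications of (M2a). The old and new clusters are connected graphs of equal Euler characteristic, and both contain the old cluster without its chords. So there is a homotopy equivalence from the old cluster to the new one fixing this subgraph. Label each old chord by the value of its image path. Every link group of the new cluster contains the fiber part, and the new nodes carry nothing more. So we obtain the required epimorphism.

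For (M4), let $\B$ be a member from which $\B'$ was obtained. Let $\ell$ be a chosen tie at $b$, and write $B=B_e*B_0$ as in Lemma~\ref{freefactor}. We lift $B$ to a subgroup $U_b''$ of $U_b'$. The generator of $B_e$ and the free generators of $B_0$ are lifted arbitrarily. The cusp factors of $B_0$ are lifted to conjugates of the constant peripheral groups, which lie in $U_b'$ by assumption.

Since $Z_{[b]}$ centralizes the peripheral groups, the isomorphism $U_b\to U_b''$ over $B$ is the identity on the groups of all bound ties. All other links at $b$ have trivial group. So replacing $U_b$ by $U_b''$, for each chosen tie, gives a diagram $\B''$ with $\Lambda(\B'')\cong\Lambda(\B)$.

After multiplying the bound ties by elements of $U_b''$, every link group at $b$ lies in the lift of $B_0$. Hence the element of $\ell$ generates a free factor of $\Lambda(\B'')$. Two chosen ties lie at different blocks, so they give two independent free factors. The only relations involving a chosen loop say that it commutes with $U_a$.

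We can therefore define a homomorphism $\Lambda(\B'')\to\Lambda(\B')$ which sends the $j$ chosen spares to generators of $U_a'$ modulo $U_a$, and is the natural map on everything else. Its image contains $U_a'$, and hence the new peripheral group of each chosen tie. That group contains the intersection of $U_b'$ with $Z_{[b]}$ and maps onto $B_e$. Together with the lift of $B_0$ it generates $U_b'$. So the homomorphism is onto.
\end{proof}

\begin{prop}\label{terminate}
There is no infinite sequence of moves.
\end{prop}

\begin{proof}
Let $c$ be the number of components left after deleting all chords from the diagram. Order the triples
\[
\bigl(\,2\,\#\text{chords}-c,\quad 2\,\#\text{ties}+\#\text{loops},\quad \#\text{free ties}\,\bigr)
\]
lexicographically. The first entry is at least $-1$. Moves (M2a) and (M5) decrease it, and the other moves preserve it. Each of the other moves, except (M2d), decreases the second entry, or preserves it and decreases the third. Neither (M2d) nor saturation increases the triple.

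So an infinite sequence would end with infinitely many moves (M2d). At a block that is not fibered, such a move enlarges $\overline U_b\cap P_e$ for the edge $e$ of one of its finitely many ties. This cannot continue forever, as $P_e$ is Noetherian. At a fibered block, the move either enlarges the base, which has finite index, or produces a rigid block of finite index. The latter never becomes fibered again.
\end{proof}

Call a diagram \emph{full} if $U_b=G_{[b]}$ for every block $b$.

\begin{thm}\label{progress}
From a saturated family $\F$ one can compute a finite list of moves with the following property. If some member of $\F$ generates, then either some full member of $\F$ generates, or some move on the list produces a family with a generating member.
\end{thm}

\begin{proof}
Let $\B$ be a generating member. For a port $a$, let $\widehat U_a$ be generated by $U_a$ and the elements of the spares at $a$. These elements are values of closed paths at $a$, whatever the labels of the ties are. So replacing $U_a$ by $\widehat U_a$ does not change the image. In particular, multiplying the label of a tie at $a$ by an element of $\widehat U_a$ gives another generating member.

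We go through several situations. In each of them some move produces a diagram whose image contains that of $\B$, and this move belongs to a finite list computed from $\F$ alone. After describing a situation, we assume that it does not occur. At the end we show that $\B$ is full.

\medskip
\noindent\textbf{Step 1: Ties.} If two ties at a block $b$ have edges in the same $U_b$--orbit, apply (M1). If a free tie has a nontrivial constant peripheral group, apply (M3a). From now on $\Pi_\ell\le\widehat U_a$ for every tie $\ell$ at $a$.

\medskip
\noindent\textbf{Step 2: Spares.} Suppose that a spare tie $\ell$ shares its port and side with another tie $\ell'$. Modulo the fiber group of that side, $\Pi_\ell$ has known finite index in $P_{[a]}$. So after multiplying $g_{\ell'}$ by an element of $\Pi_\ell$, the element $g_\ell g_{\ell'}^{-1}$ lies in one of finitely many known cosets, and (M2b) applies.

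If a port still has two spares, apply (M4) with $U_a'=P_{[a]}$ and $U_b'=U_bZ_{[b]}$.

Suppose that $a$ has exactly one spare, with element $z$. If $V_a$ is infinite cyclic and contains $z$, apply (M3). Do the same if $U_a=1$ and $1\ne z\in Z_v$ for an endpoint $v$ of $[a]$. For a tie, $z$ is determined up to inversion in these cases, because its image modulo the fiber group of its own side is known.

In the remaining cases with $U_a\ne1$, the group $U_a'=\langle U_a,z\rangle$ has rank two. Apply (M4) with this group. For a tie, take $U_b'$ generated by $U_b$ and $g_\ell U_a'g_\ell^{-1}\cap Z_{[b]}$.

From now on each port has either no spare, or one spare and trivial group. Moreover $\widehat U_a\cap Z_v=U_a\cap Z_v$ for each endpoint $v$ of $[a]$.

\medskip
For a cluster $\mathcal C$ over $v$, let $H_{\mathcal C}\le G_v$ be the group of values of its closed paths, taken with the port groups $\widehat U_a$. Each port of $\mathcal C$ determines an $H_{\mathcal C}$--orbit of edges at $v$. Call $\mathcal C$ \emph{folded} if these orbits are distinct and their stabilizers in $H_{\mathcal C}$ are the corresponding conjugates of the $\widehat U_a$. Steps 3--5 establish the following.

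\medskip
\noindent\textbf{Claim.} \emph{Every cluster $\mathcal C$ is folded. If $H_{\mathcal C}=G_v$, then every block of $\mathcal C$ has group $G_v$.}

\medskip
This is trivial for a cluster without blocks.

\medskip
\noindent\textbf{Step 3: Fibered blocks.} Let $b$ be fibered. If $b$ meets a chord, or if one of its ties shares its port and side with another tie, apply (M2a) or (M2b).

Let $\ell$ be a tie from $b$ to $a$. Then $1\ne\Pi_\ell\le U_a$, so $\widehat U_a=U_a$. If $u\in U_a-\Pi_\ell$, then $g_\ell ug_\ell^{-1}\notin\overline U_b$ by (T2) and Remark~\ref{fibered}(1), and (M2d) applies. So the cluster consists of $b$ and its ties and ports, with $\widehat U_a=\Pi_\ell$. The Claim holds for it by Step 1.

\medskip
\noindent\textbf{Step 4: Blocks that are close at a port.} Let $\mathcal C$ have blocks, none of them fibered. Put $Q=Q_v$, and write $B$ for the image of a block group in $Q$. For each $B$--orbit of edges with $B_e\ne1$ that contains the edge of no tie at this block, attach an auxiliary tie and port. Give this port the peripheral group of its tie.

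Take the groups $U_b$, $\widehat U_a$ and $\Pi_\ell$ modulo the fiber part, and give the chords trivial groups. This is a graph of groups. Let $\Gamma$ be its fundamental group and $S$ its Bass--Serre tree. Values of paths define a homomorphism $\rho\colon\Gamma\to Q$, which is injective on the vertex groups.

We attach sets to $S$ equivariantly. A port vertex $y$ has a horoball $Y_y$. A block vertex $x$ has a translate $O_x$ of its orbit $Bo$, and we let $W_x$ be the union of $O_x$ and the horoballs of the adjacent ports. These horoballs are distinct by Step 1. An edge of $S$ over a tie has a \emph{footprint}, the corresponding translate of $B_eo$.

Let $\kappa$ satisfy Proposition~\ref{gf} for all blocks of $\mathcal C$. Let $K$ be the largest displacement of $o$ by one of a fixed finite set of generators of $Q$. Let $R$ be large in terms of $\kappa$ and $K$, as required in Step 5. These constants depend only on $\F$.

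Suppose that two edges at a port vertex have footprints within $R$ of each other. This port is not auxiliary, since auxiliary vertices have valence one. So there are ties $\ell,\ell'$ on the same side of a port $a$, and $u\in\widehat U_a$, such that $g_\ell ug_{\ell'}^{-1}$ moves $o$ by at most $R$, where $\ell\ne\ell'$ or $u\notin\Pi_\ell$. This element lies in one of finitely many known cosets of $Z_v$.

If $\ell\ne\ell'$, replace $g_{\ell'}$ by $g_{\ell'}u^{-1}$ and apply (M2b). Suppose that $\ell=\ell'$. Then $g_\ell ug_\ell^{-1}$ lies outside the base. If $a$ has no spare, apply (M2d). Otherwise $u$ is a power of the element $z$ of the spare, so $g_\ell zg_\ell^{-1}$ also lies in one of finitely many known cosets of $Z_v$. If the spare is a loop, apply (M2c). If it is a tie, it lies on the opposite side by Step 2. By (S3) there are then only finitely many possibilities for $z$, and (M3a) applies.

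\medskip
\noindent\textbf{Step 5: Chords.} Let $S_0$ be a component of $S$ with the chords deleted, and let $\Gamma_0$ be its stabilizer. Consider a reduced path $x_0,y_1,x_1,\dots,y_n,x_n$ in $S_0$ with $n\ge1$, and points $p\in W_{x_0}-Y_{y_1}$ and $p'\in W_{x_n}-Y_{y_n}$. Join $p$ to $Y_{y_1}$, each horoball to the next, and $Y_{y_n}$ to $p'$ by shortest segments. Connect these by segments inside the horoballs.

By Proposition~\ref{gf}(b) and Step 4, the segments inside the horoballs have length at least $R-2\kappa$. The angles at their ends therefore tend to $\pi$ as $R$ grows. The segments between horoballs have length at least $100$. So for a computable $R$ the whole path is a uniform quasigeodesic, and $d(p,p')>K$. We conclude that:
\begin{itemize}
\item distinct port vertices of $S_0$ have distinct horoballs;
\item distinct block vertices of $S_0$ have orbits more than $K$ apart;
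\item the closed convex hull $C$ of $\bigcup_{x\in S_0}W_x$ lies within a computable distance of this union;
\item an element of $\Gamma_0$ fixing no vertex translates along a quasigeodesic.
\end{itemize}
Thus $\rho$ is injective on $\Gamma_0$, and $C$ contains the axis, fixed point or horoball of each nontrivial element of $\rho(\Gamma_0)$.

A point moved by at most $10$ by a nontrivial element of $Q$ lies at distance less than $\theta$ from its axis, fixed point or horoball, where $\theta$ is computed from the polyhedron of $Q$. So Lemma~\ref{nielsen} applies to the free splitting of $\Gamma$ along the chords.

In case (1) of that lemma, the new splitting has an edge joining components that contain vertices $x,y$ whose orbits or horoballs are a bounded distance apart. Some point $qo$ with $q\in Q$ is then within a bounded distance of both. For two distinct horoballs, take a point close to the end of their common perpendicular. Relative to $q$, there are finitely many possibilities for the position of each such block or horoball.

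In case (2), project the point of small displacement to the convex hull of the limit set of $Q$. If it lies deeper than $L$ in a horoball, then the element preserves that horoball, and we let $x=y$ be a new port there. Otherwise the point is within a bounded distance of $Qo$, and we let $x=y$ be a new block. Again we choose $qo$ nearby.

In both cases apply (M5), placing $w$ at $q$ and keeping the auxiliary ports among $x,y$. Label the new links by lifts to $G$ of the elements given by the new splitting. Modulo the fiber part, the old chords are values of paths in the new cluster. So the image is unchanged.

There remains case (0). An element of $\ker\rho$ then stabilizes $S_0$, so $\rho$ is injective. Hence $H_{\mathcal C}\cap Z_v$ is the fiber part. All port vertices of $S$ have distinct horoballs, so $\mathcal C$ is folded.

Also all block vertices of $S$ have orbits more than $K$ apart. Suppose that $H_{\mathcal C}=G_v$, and let $x$ be a block vertex with $o\in O_x$. By the choice of $K$, every generator of $Q\cong\Gamma$ fixes $x$. Thus $O_x=Qo$, and $x$ is the only block vertex. Its group maps onto $Q$ and contains the fiber part $Z_v$, so it is $G_v$. This proves the Claim.

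\medskip
\noindent\textbf{Step 6: Conclusion.} Form the graph of groups whose vertices are the clusters, with groups $H_{\mathcal C}$, and whose edges are the ports having two sides, with groups $\widehat U_a$. Its fundamental group maps onto $G$, and its Bass--Serre tree maps equivariantly to $T$. By the Claim this map of trees is locally injective, and hence injective. So every $H_{\mathcal C}$ is the whole stabilizer of its vertex. By the Claim again, $\B$ is full.
\end{proof}

\section{The rank problem}

Call a tuple in $G$ \emph{good} if it generates $G$ and consists of conjugates of $\mu_1,\dots,\mu_r$ and $k$ further elements. The next lemma is a form of Weidmann's acylindrical accessibility theorem \cite{W02}.

\begin{lem}\label{start}
One can compute $R$ such that, if there is a good tuple, then there is one whose entries move some vertex of $T$ by at most $R$.
\end{lem}

\begin{proof}
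Suppose that a good tuple is divided into subtuples $A_1,\dots,A_s$ and $j$ of its unrestricted entries, and that each $A_i$ moves some vertex $v_i$ by at most $R$. Initially $R=0$, $j=k$, and each $A_i$ is one conjugate of a $\mu_i$. If $r=0$ we start with one empty subtuple.

Let $\Gamma_i=\langle A_i\rangle$, and let $C_i$ be the convex hull of $\Gamma_iv_i$. It lies within $R$ of this orbit. Fixed sets have diameter at most $2$, so Lemma~\ref{nielsen} applies with $\theta=8$ and $K=0$ to the abstract free product $\Gamma=\Gamma_1*\dots*\Gamma_s*F_j$.

In case (0) the map $\Gamma\to G$ is an isomorphism. As $G$ is freely indecomposable and not cyclic, $j=0$ and only one $\Gamma_i$ is nontrivial, so we are done.

In the other cases the new splitting gives a new good tuple, made of conjugates of the $A_i$ and $j$ further elements. In case (1) we merge two subtuples or add one of these $j$ elements to a subtuple. In case (2) one of them forms a new subtuple. Each time $2j+s$ decreases, and $R$ increases by a computable amount.
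\end{proof}

\begin{thm}\label{main}
Given a standard group $G$, the elements $\mu_1,\dots,\mu_r$ and the number $k$, one can decide whether $G$ has a good tuple.
\end{thm}

\begin{proof}
A tuple as in Lemma~\ref{start} gives a generating diagram as follows. Conjugate so that the vertex $v$ of that lemma is a representative, and take a base block located at $v$. For an unrestricted entry $g$, attach a closed path with value $g$ following the geodesic $[v,gv]$. Each vertex of the geodesic is represented by a chord, and each edge by a port with two ties. For a conjugate of $\mu_i$, attach a path of the same kind ending at a port with group $\langle\mu_i\rangle$. All other node groups are trivial, and ties are free where this is allowed.

These paths have computably bounded length. The labels of the ties can be taken from a fixed finite set, since the chords absorb elements of the vertex groups. The fundamental group is $F_k*\langle\mu_1\rangle*\dots*\langle\mu_r\rangle$ for every choice of labels. After saturating, we obtain finitely many sound families, one of which has a generating member if $G$ has a good tuple.

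To each family apply all the moves listed by Theorem~\ref{progress}, and repeat with the resulting families. By Propositions~\ref{computable} and~\ref{terminate} and K\"onig's lemma, this process stops after producing finitely many families. They are sound by Proposition~\ref{sound}.

If one of them has a full generating member, then $G$ has a good tuple, because that member is small. Conversely, if $G$ has a good tuple, then Theorem~\ref{progress} shows that one of them has a full generating member.

It remains to test a family for this property. A member is full when every base is the whole vertex group and every non-rigid block has modulus $1$. This is a local condition, so Proposition~\ref{decide} decides whether a full member exists. All full members have the same image, since the block groups absorb the port groups, the loops and all variations of the labels. We compute generators for this image, and decide whether it is $G$ using the solution of the membership problem \cite{FW}.
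\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Rank is additive under free products by Grushko's theorem. By Proposition~\ref{reduce} it therefore suffices to treat standard groups. Apply Theorem~\ref{main} with $r=0$ and $k=1,2,\dots$ until the answer is positive.
\end{proof}

\begin{rem}\label{limit}
The exclusion of self-glued Seifert pieces was used only in (M4), to ensure that two chosen ties belong to different blocks. Without it, the elements $z_1,z_2$ of two spare ties at one port may both be affine functions of a single integer $x$. The index of $\langle z_1,z_2\rangle$ is then $|q(x)|$ for a quadratic polynomial $q$. To extend Proposition~\ref{decide} to this situation, one would have to decide whether $q$ takes a value all of whose prime factors lie in a set defined by Frobenius conditions. We know no algorithm for this. A twisted $I$--bundle next to a Seifert piece leads to the same difficulty.
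\end{rem}

\section{Meridional generators}

\begin{proof}[Proof of Theorem~\ref{Bthm}]
Split the link along spheres into non-split links. Its group is the free product of their groups. The retraction onto one factor kills the meridians of the others, so the meridional rank is additive. We may therefore assume that the link is non-split.

The unknot and the Hopf link are recognized by their abelian groups, and have meridional ranks $1$ and $2$. The exterior of any other non-split link is irreducible and admissible and has incompressible boundary. If it is Seifert fibered, its base is hyperbolic. So the proof of Proposition~\ref{reduce}, applied to this exterior, presents its group as a standard group in which the meridians lie in edge stabilizers.

For $r=1,2,\dots$ apply Theorem~\ref{main} with $k=0$ to every list $\mu_1,\dots,\mu_r$ of meridians of components, repetitions being allowed. The first $r$ with a positive answer is the meridional rank.
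\end{proof}

\end{document}
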